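\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\GK}{GKdim}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

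\begin{document}

\title[Noetherian structure algebras]{Non-degenerate linear solutions of the Yang--Baxter equation and Noetherian structure algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Structure algebras of finite non-degenerate set-theoretic solutions of the Yang--Baxter equation are known to be Noetherian. We investigate this phenomenon for linear solutions. Let $R$ be a non-degenerate solution on a vector space of dimension $d$ over an arbitrary field. We prove that its algebra of quantum matrices is Noetherian if and only if it has subexponential growth, and that it then grows no faster than a polynomial algebra in $d^2$ variables. In this case the structure algebra of $R$ is left and right Noetherian and has the Hilbert series of a commutative algebra with $d$ generators. Its Gelfand--Kirillov dimension equals $d$ precisely when it has finite global dimension, and then it is an Artin--Schelter regular Koszul domain. As an application, every finitely generated coquasitriangular Hopf algebra of subexponential growth is Noetherian. The main tool is a theorem that extends Hopf algebra actions to free skew fields.
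\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a field $K$ and a $K$-vector space $V$ of finite dimension $d\geq 1$. By a \emph{solution} $(V,R)$ of the Yang--Baxter equation we mean an endomorphism $R$ of $V\otimes V$ such that $R_1R_2R_1=R_2R_1R_2$, where $R_i$ denotes $R$ acting on the tensor factors $i$ and $i+1$. Two quadratic algebras are attached to a solution \cite{Manin,FRT}. The first is the \emph{structure algebra}
\[A(V,R)=T(V)/(\im(R-\id)),\]
which plays the role of a polynomial algebra. The second is the algebra of \emph{quantum matrices} $B(V,R)$ of Faddeev, Reshetikhin and Takhtajan, which is itself the structure algebra of a solution on $V^*\otimes V$. For the flip, these are the polynomial algebras in $d$ and in $d^2$ variables. One would like to know for which solutions they still satisfy the Hilbert basis theorem.

Much is known for the set-theoretic solutions $(X,r)$ proposed by Drinfeld \cite{Dr}, where $R$ is induced by a map $r$ on $X\times X$ for a basis $X$ of $V$. Gateva-Ivanova and Van den Bergh \cite{GIVdB} (see also \cite{ESS}) showed that an involutive non-degenerate solution gives a Noetherian Artin--Schelter regular Koszul domain. Jespers, Kubat and Van Antwerpen \cite{JKVA} proved that the structure algebra of every bijective non-degenerate solution is Noetherian of Gelfand--Kirillov dimension at most $|X|$, and that equality, as well as finite global dimension, characterizes the involutive solutions. Colazzo, Jespers, Van Antwerpen and Verwimp \cite{CJVV} treated left non-degenerate solutions by means of YB-semitrusses. They obtained the bound $|X|$ in that generality, and they proved that the structure algebra is left Noetherian if the diagonal map is bijective. This last condition was removed in \cite{CJKV}. All these proofs depend on the structure monoid and on finite permutation groups that act on it.

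Neither tool exists for a linear solution, and the results themselves fail. Gurevich \cite{Gu} constructed involutive non-degenerate solutions whose structure algebras grow exponentially, and such algebras are not Noetherian by a theorem of Stephenson and Zhang \cite{SZ}. Positive results have required additional structure. For the standard quantum groups one uses the triangular shape of the relations \cite{BG}. Cohen, Westreich and Zhu \cite{CWZ} dealt with quantum commutative algebras over triangular semisimple Hopf algebras (see the survey \cite{Sk}), and Gelaki \cite{Ge} with twists of nilpotent algebraic groups. An equivariant Hilbert basis theorem is studied for symmetric tensor categories \cite{CEO}, and has recently been established for the finite ones in positive characteristic, see \cite[Section 4]{CFNO}.

The purpose of this paper is to show that, for non-degenerate solutions, exponential growth of $B(V,R)$ is the only obstruction. Here non-degenerate means that $R$ and its partial transpose are bijective. This is the usual rigidity condition, and for set-theoretic solutions it has the usual meaning. No assumption is made on the field, on the eigenvalues of $R$ or on the shape of the relations, and the algebras need not satisfy a polynomial identity.

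Section~\ref{sec:prelim} contains the necessary background. Our main result, proved in Section~\ref{sec:algebra}, is the following (Theorem~\ref{thm:matrices}).

\begin{thmx}\label{A}
For a non-degenerate solution $(V,R)$ with $\dim V=d$, the following conditions on $B=B(V,R)$ are equivalent.
\begin{enumerate}
\item $B$ has subexponential growth.
\item $B$ is left Noetherian.
\item $B$ is right Noetherian.
\item $\dim B_n\leq\binom{n+d^2-1}{n}$ for all $n$.
\end{enumerate}
\end{thmx}

In particular, intermediate growth does not occur. The space $B_n$ is dual to the centralizer of the braid group in $\End(V^{\otimes n})$. So either these centralizers grow exponentially, or they are never larger than the classical Schur algebras. We call the solutions in Theorem~\ref{A} \emph{amenable}. Among them are the finite non-degenerate set-theoretic solutions and all their twists by scalars, the solutions that come from finite-dimensional Hopf algebras, and the solutions that come from quantum groups. The set-theoretic theory extends to this class as follows (Theorems~\ref{thm:noeth} and~\ref{thm:regular}).

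\begin{thmx}\label{B}
Let $(V,R)$ be an amenable solution with $\dim V=d$. Then $A=A(V,R)$ is left and right Noetherian. For every graded one-sided ideal $L$ of $A$ there is a monomial ideal $J$ of $K[y_1,\dots,y_d]$ such that $A/L$ and $K[y_1,\dots,y_d]/J$ have the same Hilbert series. In particular, $\GK A$ is an integer and $\GK A\leq d$.
\end{thmx}

\begin{thmx}\label{C}
In the situation of Theorem~\ref{B}, $\GK A=d$ if and only if $A$ has finite global dimension. In this case $A$ is an Artin--Schelter regular Koszul domain with Hilbert series $(1-t)^{-d}$, and it embeds in a polynomial ring in $d$ central variables over a skew field.
\end{thmx}

The relation between growth and the Noetherian property is also a basic question for Hopf algebras, see \cite{Go}. We settle one direction in the coquasitriangular case (Corollary~\ref{cor:hopf}).

\begin{thmx}\label{D}
A finitely generated coquasitriangular Hopf algebra of subexponential growth is left and right Noetherian, and its Gelfand--Kirillov dimension is an integer.
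\end{thmx}

The proofs rest on one construction. We build a skew field $D$ such that $D\otimes A$ is a cyclic module over the polynomial ring $D[y_1,\dots,y_d]$. This can be viewed as a linear counterpart of the I-structures in \cite{TVdB,GIVdB}. The skew field is obtained by adjoining generic coordinates $d$ times, and the difficulty is that $R$ has to extend to the resulting free skew fields. Section~\ref{sec:fields} shows that subexponential growth guarantees this (Theorem~\ref{thm:extension}). We use Cohn's theory of free ideal rings \cite{Co}, the description of non-commutative rank by shrinking subspaces (see \cite{FR}), and the classical principle that a canonical destabilizing subobject in the sense of Harder and Narasimhan \cite{HN} inherits all symmetries. The new step combines this principle with a F\o lner type estimate and the fundamental theorem of Hopf modules. For extensions of Hopf actions to classical rings of quotients we refer to \cite{SVO}.

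\section{Non-degenerate solutions and Yetter--Drinfeld modules}\label{sec:prelim}

A sequence $(a_n)$ has \emph{subexponential growth} if $\limsup a_n^{1/n}\leq1$. For a graded algebra this refers to the dimensions of the homogeneous components. For an algebra generated by a finite-dimensional subspace $C\ni1$ it refers to the numbers $\dim C^n$. We write $\tau$ for the flip.

Let $(V,R)$ be a solution, let $v_1,\dots,v_d$ be a basis of $V$, and write $R(v_i\otimes v_j)=\sum R_{ij}^{kl}v_k\otimes v_l$. The solution is \emph{non-degenerate} if $R$ is bijective and the matrix $(R_{ij}^{kl})$, with rows indexed by $(i,k)$ and columns by $(j,l)$, is invertible.

Let $R^t$ be the transpose of $R$ on $V^*\otimes V^*=(V\otimes V)^*$, where the factors are paired in the given order. On $\widetilde V=V^*\otimes V$ consider the solution $\widetilde R$ that acts as $(R^t)^{-1}$ on the two factors $V^*$ and as $R$ on the two factors $V$. Then
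\[B(V,R)=A(\widetilde V,\widetilde R).\]
This is the usual algebra with relations $RT_1T_2=T_1T_2R$. Indeed, if we identify $\widetilde V^{\otimes n}$ with $\End(V^{\otimes n})^*$, then $\widetilde R_i$ is the transpose of conjugation by $R_i$. Hence
\begin{equation}\label{eq:centralizer}
B(V,R)_n^*=\{\varphi\in\End(V^{\otimes n})\mid \varphi R_i=R_i\varphi \text{ for } 1\leq i<n\}.
\end{equation}

\subsection{Amenable solutions}\hfill

Let $H$ be a Hopf algebra with bijective antipode $S$. We use the notation $\Delta(h)=h_1\otimes h_2$ and refer to \cite{Mo} for generalities. A \emph{Yetter--Drinfeld module} is a left module and left comodule, with coaction $v\mapsto v_{-1}\otimes v_0$, such that
\[(h\cdot v)_{-1}\otimes(h\cdot v)_0=h_1v_{-1}S(h_3)\otimes h_2\cdot v_0 .\]
The finite-dimensional ones form a rigid braided category, with braiding $v\otimes w\mapsto v_{-1}\cdot w\otimes v_0$. In such a category left and right duals are isomorphic. The braiding of each object with itself is a non-degenerate solution. Conversely, every non-degenerate solution arises in this way for some Hopf algebra with bijective antipode \cite{Sch,Ta}.

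\begin{definition}
For a finite-dimensional Yetter--Drinfeld module $V$, let $c_n(V)$ be the dimension of the image of $H$ in $\End(V^{\otimes n})$. We call $V$ \emph{amenable} if $c_n(V)$ has subexponential growth. A solution is \emph{amenable} if it is the braiding of some amenable Yetter--Drinfeld module.
\end{definition}

Theorem~\ref{thm:matrices} will show that this agrees with the terminology of the introduction.

\begin{lemma}\label{lem:amenable}
Let $(V,R)$ be a non-degenerate solution.
\begin{enumerate}
\item If $B(V,R)$ has subexponential growth, then $(V,R)$ is amenable.
\item If $(V,R)$ is amenable, then so are $(V,\tau R^{-1}\tau)$ and $(\widetilde V,\widetilde R)$.
\item $A(V,\tau R^{-1}\tau)=A(V,R)^{op}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Realize $V$ as a Yetter--Drinfeld module. The maps $R_i$ are $H$-linear, so $c_n(V)\leq\dim B(V,R)_n$ by \eqref{eq:centralizer}.

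(2) With the same action and the coaction $v\mapsto S^{-1}(v_{-1})\otimes v_0$, the space $V$ is a Yetter--Drinfeld module over $H^{cop}$. It has braiding $\tau R^{-1}\tau$ and the same numbers $c_n$. The dual $V^*$ has braiding $\tau R^t\tau$, and also the same numbers $c_n$. So $V^*$, regarded over $H^{cop}$, has braiding $(R^t)^{-1}$. Thus $\widetilde V$ is a Yetter--Drinfeld module over $H^{cop}\otimes H$ with braiding $\widetilde R$ and $c_n(\widetilde V)=c_n(V)^2$.

(3) This holds because $\im(R^{-1}-\id)=\im(R-\id)$.
\end{proof}

\begin{example}\label{ex:set}
Let $(X,r)$ be a finite bijective non-degenerate set-theoretic solution and write $r(x,y)=(\lambda_x(y),\rho_y(x))$. Let $R$ be any solution on $KX$ of the form
\[R(x\otimes y)=q(x,y)\,\lambda_x(y)\otimes\rho_y(x),\qquad 0\neq q(x,y)\in K.\]
It is non-degenerate. By \eqref{eq:centralizer}, $\dim B(KX,R)_n$ is at most the number of orbits of the braid group on $X^n\times X^n$. This is the number of elements of length $n$ in the structure monoid of the product solution on $X\times X$, and it grows polynomially \cite{JKVA,CJVV}. So $R$ is amenable.
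\end{example}

\begin{example}
If $H$ is finite-dimensional, then $c_n(V)\leq\dim H$ and every $V$ is amenable. This covers the solutions that come from finite-dimensional quasitriangular Hopf algebras.
\end{example}

\begin{example}\label{ex:cqt}
Let $H$ be a finitely generated coquasitriangular Hopf algebra of subexponential growth. Its antipode is bijective, and the $r$-form turns each finite-dimensional comodule $V$ into a Yetter--Drinfeld module. Let $C\subseteq H$ be the coefficient coalgebra of $V$. The matrix coefficients of the action on $V^{\otimes n}$ are obtained by pairing with elements of $C^n$. Hence $c_n(V)\leq\dim C^n$ and $V$ is amenable. This applies to the quantized coordinate rings $\cO_q(G)$, to the coordinate rings of affine algebraic groups, and to all their $2$-cocycle twists, because twisting does not change the subcoalgebras $C^n$.
\end{example}

\subsection{Coefficients and smash products}\label{sec:coeff}\hfill

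Let $V$ be an amenable Yetter--Drinfeld module. For a finite-dimensional $H$-module $X$, let $\cf(X)\subseteq H^*$ be the span of its matrix coefficients. Put
\[F_k=\cf\big((K\oplus V\oplus V^*)^{\otimes k}\big),\qquad \cO=\bigcup_{k\geq0}F_k .\]
Then $\cO$ is a Hopf subalgebra of the finite dual of $H$. The $F_k$ form an ascending chain of finite-dimensional subcoalgebras, so they are stable under left and right translation by $H$. Moreover $F_kF_l=F_{k+l}$ and $S(F_k)=F_k$. The braiding allows us to reorder tensor factors, and therefore $\dim F_k\leq\sum_{i+j\leq k}c_i(V)c_j(V)$. Consequently,
\begin{equation}\label{eq:growth}
\dim F_k \text{ has subexponential growth.}
\end{equation}
An element $g$ of an $H$-module $X$ is \emph{rational} if the function $h\mapsto h\cdot g$ belongs to $X\otimes\cO$. We then write $h\cdot g=g_{[1]}(h)g_{[0]}$. The rational elements form a right $\cO$-comodule whose subcomodules are exactly its $H$-submodules. If $X$ is an $H$-module algebra, then they form a comodule algebra.

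Let $D$ be an $H$-module algebra and let $A$ be an algebra in the category of Yetter--Drinfeld modules. The \emph{smash product} $D\#A$ is the space $D\otimes A$, with $D$ and $A$ as subalgebras and with
\[a\delta=(a_{-1}\cdot\delta)a_0\qquad(a\in A,\ \delta\in D).\]
It is an $H$-module algebra for the diagonal action. Since $S$ is bijective, a $K$-basis of $A$ is a basis of $D\#A$ over $D$ on either side.

Finally, let $Z$ be the dual of $V$ for which the element
\begin{equation}\label{eq:coev}
\textstyle\sum_i z_i\otimes v_i\in Z\otimes V
\end{equation}
is both invariant and coinvariant. Here $z_1,\dots,z_d$ is the basis dual to $v_1,\dots,v_d$. Note that $\cf(Z)\subseteq F_1$.

\section{Hopf actions on free skew fields}\label{sec:fields}

We keep the notation of Subsection~\ref{sec:coeff}. An $H$-module algebra $D$ is called an \emph{admissible skew field} if it is a skew field and is generated, as a skew field, by its rational elements. The field $K$ is an example. This section is devoted to the following theorem.

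\begin{theorem}\label{thm:extension}
If $D$ is an admissible skew field, then $D\#T(Z)$ is an $H$-module subalgebra of an admissible skew field.
\end{theorem}

Fix an admissible skew field $D$ and let $G$ be its subalgebra of rational elements. The first lemma combines two familiar arguments: Artin's lemma, in its version for Hopf actions (compare \cite{BCF}), and the fact that slow growth forces the Ore condition.

\begin{lemma}\label{lem:ore}
$G$ is a left and right Ore domain, and $D$ is its ring of quotients.
\end{lemma}
\begin{proof}
Let $G_k$ consist of those $g$ for which the function $\hat g\colon h\mapsto h\cdot g$ belongs to $D\otimes F_k$. Then $G_kG_l\subseteq G_{k+l}$, and $E=G_0$ is the skew field of invariants.

Let $g_1,\dots,g_n\in G_k$ be left independent over $E$. We claim that the $\hat g_a$ are left independent over $D$. Otherwise choose a shortest relation $\sum_a\delta_a(h'\cdot g_a)=0$, valid for all $h'\in H$, in which one coefficient equals $1$. Substitute $S(h_2)h'$ for $h'$ and act by $h_1$. This gives $\sum_a(h\cdot\delta_a)(h'\cdot g_a)=0$. Subtracting $\varepsilon(h)$ times the original relation yields a shorter one, so $h\cdot\delta_a=\varepsilon(h)\delta_a$ for all $h$ and $a$. Thus all $\delta_a$ lie in $E$, and $h'=1$ gives a contradiction.

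Hence the left dimension $m_k$ of $G_k$ over $E$ is at most $\dim F_k$. If $g,g'\in G_c$ are non-zero and $Gg\cap Gg'=0$, then $m_{k+c}\geq2m_k$ for all $k$, contrary to \eqref{eq:growth}. So $G$ is left Ore. The argument on the right is the same, except that one substitutes $S^{-1}(h_1)h'$ and acts by $h_2$. The ring of quotients of $G$ is a skew subfield of $D$ that contains $G$, and so it equals $D$.
\end{proof}

In particular, $D\otimes_G-$ is an exact functor.

\subsection{Pencils}\hfill

Put $\cT=D\#T(Z)$. This graded ring is the tensor ring of the $D$-bimodule $DZ$. Put $\bar Z=K\oplus Z$ and $\Lambda=\cT_0\oplus\cT_1=D\bar Z=\bar ZD$. We also have $G\bar Z=\bar ZG$. For a left $G$-module $Q$ we regard $\bar Z\otimes Q=G\bar Z\otimes_GQ$ as a left $G$-module. The functor $\bar Z\otimes-$ is exact and commutes with $D\otimes_G-$. If $Q$ is a left vector space over $D$ (for short, a $D$-space), then $\bar Z\otimes Q=\Lambda\otimes_DQ$.

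A \emph{pencil} $N=(P,Q)$ is a pair of left $G$-modules together with a $G$-linear map $f\colon P\to\bar Z\otimes Q$. Pencils form an abelian category. A pencil is \emph{equivariant} if $H$ acts on $P$ and $Q$, with $h\cdot(gx)=(h_1\cdot g)(h_2\cdot x)$, and $f$ is $H$-linear. In that case $D\otimes_GN$ is equivariant for the diagonal action.

We call $N$ \emph{finite} if $P$ and $Q$ are finite-dimensional $D$-spaces. Subpencils of a pencil of $D$-spaces are always understood to consist of $D$-subspaces. The \emph{defect} of a finite pencil is
\[\partial(N)=\dim_DP-\dim_DQ.\]
It is additive on exact sequences. A finite pencil is \emph{positive} if all its non-zero quotients have positive defect. Quotients and extensions of positive pencils are positive, and hence so are finite sums of positive subpencils. For any pencil $N$ of $D$-spaces, let $N^+$ be the sum of its positive subpencils. Every morphism $N\to N'$ maps $N^+$ into $N'^+$. If $N'$ is a finite subpencil and $Y$ is a positive subpencil, then
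\begin{equation}\label{eq:add}
\partial(N'+Y)=\partial(N')+\partial(Y/(Y\cap N'))\geq\partial(N'),
\end{equation}
with equality only if $Y\subseteq N'$.

\begin{lemma}\label{lem:plus}
If $N$ is finite, then $N^+$ is the smallest subpencil of maximal defect. In particular, $N^+=0$ if and only if no subpencil of $N$ has positive defect.
\end{lemma}
\begin{proof}
By \eqref{eq:add}, every subpencil of maximal defect contains $N^+$. Let $Y$ be minimal among these subpencils. Its proper subpencils have smaller defect, so $Y$ is positive and $Y\subseteq N^+$.
\end{proof}

\subsection{Twisting}\hfill

Let $C$ be a non-zero finite-dimensional subcoalgebra of $H$. For a left $G$-module $X$ put
\[X^C=X\otimes C^*,\qquad X^{\cO}=X\otimes\cO .\]
We regard their elements as $X$-valued functions on $C$ and on $H$, respectively, and we let $G$ act by
\begin{equation}\label{eq:twist}
(g\varphi)(h)=(h_1\cdot g)\varphi(h_2).
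\end{equation}
On $X^{\cO}$ this reads $g(x\otimes\varphi)=g_{[0]}x\otimes g_{[1]}\varphi$. If $X$ is a module over $D$ or over $\cT$, then the same formula makes $X^C$ a module over $D$ or over $\cT$. We reserve the notation $X\otimes C^*$ for the untwisted module, a direct sum of $\dim C$ copies of $X$.

The formula $\theta(z\otimes\varphi)(h)=h_1\cdot z\otimes\varphi(h_2)$ defines natural $G$-linear maps
\[\theta\colon\bar Z\otimes X^C\to(\bar Z\otimes X)^C,\qquad \theta\colon\bar Z\otimes X^{\cO}\to(\bar Z\otimes X)^{\cO}.\]
They are bijective, with inverses given by the same formula with $S(h_1)$ in place of $h_1$. So a pencil $N=(P,Q)$ gives pencils $N^C=(P^C,Q^C)$ and $N^{\cO}=(P^{\cO},Q^{\cO})$. Their structure map is $f$, applied pointwise, followed by $\theta^{-1}$.

The pencil $N^{\cO}$ is always equivariant, for the action $(h\cdot\varphi)(h')=\varphi(h'h)$. Furthermore, $\cO$ acts on it by endomorphisms, through right multiplication on the second tensor factor. With these two structures, $P\otimes\cO$ and $Q\otimes\cO$ are the standard right Hopf modules over $\cO$.

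\begin{lemma}\label{lem:twist}
Let $N$ be a finite pencil.
\begin{enumerate}
\item For every finite-dimensional $D$-space $X$ we have $\dim_DX^C=\dim C\cdot\dim_DX$.
\item If $N$ is equivariant, then $N^+$ is stable under $H$.
\item There is an isomorphism of pencils $\Phi\colon(N\otimes C^*)^{\cO}\to(N^C)^{\cO}$ which maps $X_0\otimes C^*\otimes F_k$ onto itself, for every $k$ and every $K$-subspace $X_0$ of $P$ or of $Q$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $X$ be a $D$-space with a compatible $H$-action. The map $\Psi\colon X\otimes C^*\to X^C$ given by $(\Psi\varphi)(c)=c_1\cdot\varphi(c_2)$ is $D$-linear. Replacing $c_1$ by $S(c_1)$ gives its inverse. Taking $X=D$ proves (1).

If $N$ is equivariant, then $\Psi$ is an isomorphism of pencils $N\otimes C^*\to N^C$. So the maximal defect of a subpencil of $N^C$ is $\dim C\cdot\partial(N^+)$, and $(N^C)^+=\Psi(N^+\otimes C^*)$. By (1), the subpencil $(N^+)^C$ also has this defect. Lemma~\ref{lem:plus} yields $\Psi(N^+\otimes C^*)\subseteq(N^+)^C$. Applying this to $x\otimes\varepsilon$, with $x$ in a component of $N^+$, we find that $c\cdot x$ lies in that component for all $c\in C$. As $H$ is the union of its finite-dimensional subcoalgebras, (2) follows.

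For (3), regard the elements of both pencils as functions $\psi(h,c)$ on $H\times C$. An element $g\in G$ acts by $(h_1\cdot g)\psi(h_2,c)$ on $(N\otimes C^*)^{\cO}$, and by $(c_1h_1\cdot g)\psi(h_2,c_2)$ on $(N^C)^{\cO}$. Put
\[(\Phi\psi)(h,c)=\psi(c_1h,c_2).\]
Then
\[\Phi(g\psi)(h,c)=(c_1h_1\cdot g)\psi(c_2h_2,c_3)=(g\,\Phi\psi)(h,c).\]
The same computation, with $z\in\bar Z$ in place of $g$, shows that $\Phi$ is compatible with the maps $\theta$. Clearly $\Phi$ commutes with $f$ applied pointwise. Its inverse sends $\psi$ to $(h,c)\mapsto\psi(S^{-1}(c_1)h,c_2)$. The last assertion holds because $F_k$ is stable under translation.
\end{proof}

The $D$-spaces $D\otimes_GX^{\cO}$ are usually infinite-dimensional, and we measure them by means of the $F_k$. For a $K$-subspace $X_0$ of $X$, let $[X_0,k]$ be the $D$-subspace of $D\otimes_GX^{\cO}$ spanned by $X_0\otimes F_k$.

\begin{lemma}\label{lem:size}
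Let $X$ be a finite-dimensional $D$-space, $W$ a $D$-subspace and $X_0$ a finite-dimensional $K$-subspace.
\begin{enumerate}
\item $X^{\cO}$ embeds in $D\otimes_GX^{\cO}$.
\item $\dim_D[X_0,k]\geq\dim_D(DX_0)\cdot\dim F_k$ for all $k$.
\item There exists $c$ such that, for all $k$,
\[\dim_D\big([X_0,k]\cap(D\otimes_GW^{\cO})\big)\leq\dim_DW\cdot\dim F_{k+c}.\]
\end{enumerate}
\end{lemma}
\begin{proof}
The map $g\otimes\varphi\mapsto g_{[0]}\otimes g_{[1]}\varphi$ is a bijection of $G\otimes\cO$, with inverse $g\otimes\varphi\mapsto g_{[0]}\otimes S(g_{[1]})\varphi$. So $G^{\cO}$ is a free $G$-module on the elements $1\otimes\varphi$, where $\varphi$ runs through a basis of $\cO$. Applied to $D$-independent elements of $X_0$, this gives (2).

Choose a $D$-basis $e_1,\dots,e_n$ of $X$ such that $e_1,\dots,e_m$ is a basis of $W$. By Lemma~\ref{lem:ore}, after replacing each $e_a$ by $s^{-1}e_a$ for a suitable $0\neq s\in G$, we may assume that $X_0\subseteq\bigoplus_aGe_a$. As $X_0$ is arbitrary, $X^{\cO}$ is a directed union of free modules, and (1) follows. Only finitely many coefficients $g\in G$ are needed to express a basis of $X_0$ in the $e_a$, and
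\[ge_a\otimes\varphi=g_{[0]}\big(e_a\otimes S(g_{[1]})\varphi\big).\]
Hence $[X_0,k]\subseteq\bigoplus_a[Ke_a,k+c]$ for some $c$ independent of $k$. The intersection of this direct sum with $D\otimes_GW^{\cO}$ is the sum of its first $m$ terms. This proves (3).
\end{proof}

We can now prove the key step: twisting does not create subpencils of positive defect.

\begin{proposition}\label{prop:key}
Let $N$ be a finite pencil. If $N^+=0$, then $(N^C)^+=0$.
\end{proposition}
\begin{proof}
Write $N\otimes C^*=(P,Q)$, with structure map $f$. This pencil is a direct sum of copies of $N$, so it has no subpencil of positive defect. Consider the equivariant pencil
\[\mathbf N=D\otimes_G(N\otimes C^*)^{\cO}.\]
We first show that $\mathbf N^+$ comes from a subpencil of $(P,Q)$, and then we compare dimensions.

\emph{Step 1.} Let $P_0\subseteq P$ and $Q_0\subseteq Q$ be finite-dimensional $K$-subspaces with $f(P_0)\subseteq\bar Z\otimes Q_0$. Because $\cf(\bar Z)\subseteq F_1$, the pair $([P_0,k],[Q_0,k+1])$ is a finite subpencil of $\mathbf N$. It is stable under $H$. Every finite subpencil of $\mathbf N$ lies in one of this form, so Lemma~\ref{lem:twist}(2) shows that $\mathbf N^+$ is stable under $H$. It is also stable under right multiplication by $\cO$, since $\cO$ acts by endomorphisms.

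Thus the intersections of the two components of $\mathbf N^+$ with $P\otimes\cO$ and $Q\otimes\cO$ are Hopf submodules. By the fundamental theorem of Hopf modules \cite[Theorem 1.9.4]{Mo}, they equal $U\otimes\cO$ and $U'\otimes\cO$ for some $K$-subspaces $U\subseteq P$ and $U'\subseteq Q$. By the Ore condition, these intersections span the components of $\mathbf N^+$ over $D$.

For $u\in U$ we have $\theta^{-1}(f(u)\otimes1)\in\bar Z\otimes U'\otimes\cO$. This space is stable under $\theta$, so $f(u)\in\bar Z\otimes U'$. Therefore $(DU,DU')$ is a subpencil of $(P,Q)$. Putting $m=\dim_DDU$ and $m'=\dim_DDU'$, we obtain
\begin{equation}\label{eq:mm}
m\leq m'.
\end{equation}
Let $U_0'$ be a finite-dimensional $K$-subspace of $U'$ that spans $DU'$ over $D$. Choose a positive subpencil $Y$ of $\mathbf N$ whose second component contains $U'_0\otimes1$.

\emph{Step 2.} Let $(X,X')$ be any subpencil of $N^C$, and put $n=\dim_DX$ and $n'=\dim_DX'$. Let $X_0$ be the $K$-span of a $D$-basis of $X$. Choose a finite-dimensional $K$-subspace $X_0'$ of $X'$ such that the structure map sends $X_0$ into $\bar Z\otimes X'_0$. Then $([X_0,k],[X'_0,k+1])$ is a subpencil of $D\otimes_G(N^C)^{\cO}$. Let $N_k\subseteq\mathbf N$ be the subpencil that corresponds to it under $\Phi$.

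In what follows $c$ denotes a sufficiently large constant that does not depend on $k$. By Lemma~\ref{lem:size},
\begin{equation}\label{eq:lower}
\partial(N_k)\geq n\dim F_k-n'\dim F_{k+c}.
\end{equation}
Put $Y_k=N_k^++YF_k$, where $YF_k$ is the sum of the images of $Y$ under right multiplication by the elements of $F_k$. This is a positive subpencil of $\mathbf N$, and $\partial(Y_k)\geq\partial(N_k)$ by \eqref{eq:add} and Lemma~\ref{lem:plus}.

The second component of $Y_k$ contains $[U'_0,k]$. By Lemma~\ref{lem:twist}(3), the first component is contained in $[P_0,k+l]$ for some finite-dimensional $K$-subspace $P_0$ of $P$ and some $l$, both independent of $k$. Since $Y_k\subseteq\mathbf N^+$, the first component is also contained in $D\otimes_G(DU)^{\cO}$. Lemma~\ref{lem:size} now gives
\begin{equation}\label{eq:upper}
\partial(N_k)\leq\partial(Y_k)\leq m\dim F_{k+c}-m'\dim F_k .
\end{equation}
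From \eqref{eq:lower} and \eqref{eq:upper} we get
\[(n+m')\dim F_k\leq(n'+m)\dim F_{k+c}\qquad\text{for all }k.\]
By \eqref{eq:growth}, this forces $n+m'\leq n'+m$. Together with \eqref{eq:mm} it yields $n\leq n'$. So $N^C$ has no subpencil of positive defect.
\end{proof}

\subsection{Extending the action}\hfill

An $n\times n$ matrix is \emph{full} if it is not the product of an $n\times(n-1)$ and an $(n-1)\times n$ matrix. We need the following facts on the tensor ring $\cT$, see \cite[Sections 2.6, 5.8 and 7.5]{Co}.
\begin{enumerate}
\item[(F1)] $\cT$ is a free ideal ring, and every graded submodule of $\cT^n$ is free on a homogeneous basis.
\item[(F2)] The ring $\mathcal U$ obtained from $\cT$ by universally inverting all full matrices is a skew field that contains $\cT$ and is generated by $\cT$ as a skew field. A square matrix over $\cT$ is full if and only if it is invertible over $\mathcal U$.
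\item[(F3)] For every square matrix $L$ over $\cT$, some diagonal sum $L\oplus I$ can be transformed, by multiplying on both sides with invertible matrices over $\cT$, into a matrix with entries in $\Lambda$.
\end{enumerate}
An $n\times n$ matrix $L$ with entries in $\Lambda$ defines a finite pencil $N_L=(D^n,D^n)$, with structure map $u\mapsto uL\in\Lambda^n$ on row vectors. The following criterion is due to Cohn (see also \cite{FR}). We include the short proof in the form needed here.

\begin{lemma}\label{lem:full}
$L$ is full if and only if $N_L^+=0$.
\end{lemma}
\begin{proof}
Suppose $(U,U')$ is a subpencil of positive defect. Then the rows of $L$ lie in a submodule of $\cT^n$ generated by $\dim_DU'+(n-\dim_DU)<n$ elements, so $L$ is not full.

Conversely, suppose the rows of $L$ lie in a submodule $M$ of $\cT^n$ generated by fewer than $n$ elements. The highest homogeneous components of the elements of $M$ span a graded submodule of $\cT^n$. Lift a homogeneous basis of this submodule to elements $q_i\in M$. These form a basis of $M$, and $\deg\sum p_iq_i=\max(\deg p_i+\deg q_i)$ for all $p_i\in\cT$. There are fewer than $n$ of them, because $\cT$ maps onto $D$.

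Say $a$ of the $q_i$ have degree $0$ and $b$ have degree $1$. For $u\in D^n$, the expansion of $uL$ involves only these elements, and those of degree $1$ have coefficients in $D$. Let $U$ be the subspace of all $u$ for which these $b$ coefficients vanish, and let $U'$ be the $D$-span of the $q_i$ of degree $0$. Then $(U,U')$ is a subpencil of defect at least $n-b-a>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:extension}]
For a finite-dimensional subcoalgebra $C$ of $H$, the action of $H$ gives an algebra homomorphism into the convolution algebra,
\[\phi_C\colon\cT\to\Hom(C,\mathcal U)=\mathcal U\otimes C^*,\qquad\phi_C(p)(c)=c\cdot p.\]
We claim that it sends every full matrix $L$ to an invertible matrix. By (F3), we may assume that $L$ is an $n\times n$ matrix with entries in $\Lambda$. As $S$ is bijective, it is enough to prove the claim for the subcoalgebras $S(C)$.

The left $\cT$-module $\cT^C$ is free on the elements $1\otimes\gamma$, where $\gamma$ runs through a basis of $C^*$, by the argument with $\Psi$ in Lemma~\ref{lem:twist}. Pointwise right multiplication by $L$ is an endomorphism of $(\cT^C)^n$. In this basis it is given by a square matrix $L^C$ with entries in $\Lambda$, and the pencil of $L^C$ is $(N_L)^C$. By Lemma~\ref{lem:full} and Proposition~\ref{prop:key}, the matrix $L^C$ is full and thus invertible over $\mathcal U$.

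Let $(c_a)$ and $(\gamma_a)$ be dual bases of $C$ and $C^*$. For $p\in\cT$ and $\gamma\in C^*$, evaluation at elements of $C$ shows that in $\cT^C$
\[p\otimes\gamma=\sum_a\big(S(c_a)\cdot p\big)(1\otimes\gamma_a\gamma).\]
Identify $(C^*)^{op}$ with $S(C)^*$ by means of $S$. The formula then says that $L^C$ is the matrix of right multiplication by $\phi_{S(C)}(L)$ on $(\mathcal U\otimes S(C)^*)^n$. This multiplication is therefore bijective, and the claim follows.

By (F2), each $\phi_C$ extends uniquely to an algebra homomorphism $\mathcal U\to\Hom(C,\mathcal U)$. By uniqueness the extensions are compatible with inclusions of subcoalgebras. So they define a bilinear map $(h,u)\mapsto h\cdot u$ such that $h\cdot(uu')=(h_1\cdot u)(h_2\cdot u')$, $h\cdot1=\varepsilon(h)1$ and $1\cdot u=u$. The expressions $h\cdot(h'\cdot u)$ and $(hh')\cdot u$ define two algebra homomorphisms $\mathcal U\to\Hom(C\otimes C',\mathcal U)$ that agree on $\cT$, and hence they are equal. Thus $\mathcal U$ is an $H$-module algebra. As a skew field it is generated by $G$ and $Z$, which consist of rational elements. So $\mathcal U$ is admissible.
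\end{proof}

\section{Algebraic structure of the structure algebra}\label{sec:algebra}

\subsection{The Noetherian property}\hfill

Let $V$ be an amenable Yetter--Drinfeld module of dimension $d$, with braiding $R$, and put $A=A(V,R)$. This is an algebra in the category of Yetter--Drinfeld modules. The braiding of $V^{\otimes m}$ with $V^{\otimes n}$ is a product of maps $R_i$, and therefore
\begin{equation}\label{eq:comm}
ab=(a_{-1}\cdot b)a_0\qquad\text{for all }a,b\in A.
\end{equation}
We give $D\#A$ the gradation in which $D$ has degree zero.

\begin{proposition}\label{prop:variables}
There exist an admissible skew field $D$ and a left $D$-basis $x_1,\dots,x_d$ of $D\otimes V$ such that, in $D\#A$, the $x_j$ commute with each other and with all elements of $A$.
\end{proposition}
\begin{proof}
Put $D_0=K$. For $1\leq j\leq d$, use Theorem~\ref{thm:extension} to embed $D_{j-1}\#T(Z)$ in an admissible skew field $D_j$. Let $z_1^{(j)},\dots,z_d^{(j)}\in D_j$ be the images of $z_1,\dots,z_d$. Put $D=D_d$ and
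\[x_j=\sum_iz^{(j)}_iv_i\in D_j\#A\subseteq D\#A.\]

By \eqref{eq:comm}, for $a,b\in A$ and $\delta\in D$,
\[a\,\delta b=(a_{-2}\cdot\delta)(a_{-1}\cdot b)a_0=\big(a_{-1}\cdot(\delta b)\big)a_0 .\]
So $A$ commutes with every $H$-invariant element of $D\#A$. The element \eqref{eq:coev} is invariant, and hence $A$ commutes with $x_j$. It is also coinvariant, so for $\delta\in D_{j-1}$ we get
\[x_j\delta=\sum_i\big((z_i)_{-1}(v_i)_{-1}\cdot\delta\big)\,(z_i^{(j)})_0(v_i)_0=\delta x_j .\]
Thus $x_j$ commutes with $D_{j-1}\#A$, which contains $x_1,\dots,x_{j-1}$.

Since $j-1<d$, there are $\delta_1,\dots,\delta_d\in D_{j-1}$, not all zero, with $\sum_iz_i^{(l)}\delta_i=0$ for all $l<j$. The $z_i^{(j)}$ are right independent over $D_{j-1}$, so $\sum_iz_i^{(j)}\delta_i\neq0$. Hence $x_j$ is not a left $D$-linear combination of $x_1,\dots,x_{j-1}$. It follows that $x_1,\dots,x_d$ is a basis.
\end{proof}

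Let $\cP=D[y_1,\dots,y_d]$ be the polynomial ring in central variables. We make $D\#A$ into a graded left $\cP$-module, by letting $D$ act by left multiplication and $y_j$ by right multiplication with $x_j$. Because $V\subseteq\sum_jDx_j$, we have
\[(D\#A)_{n+1}=(D\#A)_nV=\sum_j(D\#A)_nx_j .\]
So this module is generated by $1$. In other words, there is a surjective homomorphism of graded $\cP$-modules
\begin{equation}\label{eq:pi}
\pi\colon\cP\to D\#A,\qquad\pi(1)=1.
\end{equation}

\begin{theorem}\label{thm:noeth}
Let $(V,R)$ be an amenable solution with $\dim V=d$. Then $A=A(V,R)$ is left and right Noetherian. For every graded one-sided ideal $L$ of $A$ there is a monomial ideal $J$ of $K[y_1,\dots,y_d]$ such that $A/L$ and $K[y_1,\dots,y_d]/J$ have the same Hilbert series.

In particular, $\dim A_n\leq\binom{n+d-1}{n}$, the function $n\mapsto\dim A_n$ is eventually polynomial, and $\GK A$ is an integer not exceeding $d$.
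\end{theorem}
\begin{proof}
By parts (2) and (3) of Lemma~\ref{lem:amenable}, it suffices to consider left ideals. Let $L$ be a left ideal of $A$. For $\delta\in D$ and $a\in L$,
\[\delta a\,x_j=\delta x_ja=\sum_i\delta z_i^{(j)}\,v_ia\in D\otimes L.\]
So $D\otimes L$ is a $\cP$-submodule of $D\#A$. Therefore $L\mapsto\pi^{-1}(D\otimes L)$ is an injective, inclusion preserving map from the left ideals of $A$ to those of $\cP$. As $\cP$ is left Noetherian, so is $A$.

If $L$ is graded, then so is $I=\pi^{-1}(D\otimes L)$, and $\dim_K(A/L)_n=\dim_D(\cP/I)_n$. Fix a monomial order, and let $J$ be the monomial ideal spanned by the leading monomials of the elements of $I$. The monomials outside $J$ form a $D$-basis of $\cP/I$. This gives the equality of Hilbert series. The remaining statements are the case $L=0$.
\end{proof}

Every algebra in the category of Yetter--Drinfeld modules that satisfies \eqref{eq:comm} and is generated by an amenable submodule $V$ is a homomorphic image of $A(V,R)$. So all these algebras are Noetherian.

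For the solutions in Example~\ref{ex:set} the theorem also gives new numerical information: the growth function of the structure monoid is the Hilbert function of a commutative algebra with $|X|$ generators. It therefore obeys Macaulay's inequalities and is eventually polynomial. For quandles, the latter property is due to Davis and Schlank \cite{DS}.

\subsection{Structure algebras of maximal dimension}\hfill

For set-theoretic solutions, the bound on the Gelfand--Kirillov dimension is attained exactly in the involutive case \cite{JKVA}. For linear solutions it is attained more often, for instance by the standard solutions of Hecke type. The ring-theoretic characterization, however, remains valid.

\begin{theorem}\label{thm:regular}
Let $(V,R)$ be an amenable solution with $\dim V=d$, and let $A=A(V,R)$. The following conditions are equivalent.
\begin{enumerate}
\item $\GK A=d$.
\item $A$ has Hilbert series $(1-t)^{-d}$.
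\item $A$ has finite global dimension.
\item $A$ is an Artin--Schelter regular Koszul domain of global dimension $d$.
\end{enumerate}
If they hold, then $A$ embeds in $D[y_1,\dots,y_d]$ for some skew field $D$.
\end{theorem}
\begin{proof}
A non-zero monomial ideal of $K[y_1,\dots,y_d]$ has a quotient of dimension less than $d$. So (1) and (2) are equivalent by Theorem~\ref{thm:noeth}. Obviously (4) implies (3).

Assume (3). Since $A$ is Noetherian, the module $K$ has a finite resolution by finitely generated graded free modules. Hence the Hilbert series of $A$ is $1/p(t)$ for some polynomial $p(t)=1-dt+\cdots$. By Theorem~\ref{thm:noeth} it also equals $q(t)/(1-t)^d$ for some polynomial $q(t)$. Thus $p(t)$ is a power of $1-t$, and the coefficient of $t$ shows that $p(t)=(1-t)^d$. This proves (2).

Assume (2). Then the map $\pi$ in \eqref{eq:pi} is bijective, and we identify $D\#A$ with $\cP$ as a left $\cP$-module. Right multiplication by $a\in A$ is $\cP$-linear, because $a$ commutes with all $x_j$. So it coincides with right multiplication by an element $\iota(a)$ of $\cP$. The map $\iota\colon A\to\cP$ is an injective homomorphism of graded algebras. In particular, $A$ is a domain.

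As a right $A$-module, $\cP=D\otimes A$ is free, and $\cP\otimes_AK=D$. Hence $\cP\otimes_A-$ sends the minimal graded free resolution of $K$ to that of the $\cP$-module $D$, which is the Koszul complex. So the $i$th term of the resolution of $K$ has $\binom di$ generators, all of degree $i$. Therefore $A$ is Koszul of global dimension $d$.

The same functor gives an algebra homomorphism from $\cE=\Ext_A(K,K)$ to $\cE'=\Ext_{\cP}(D,D)$. By minimality of the resolutions, it maps a $K$-basis of $\cE$ to a basis of $\cE'$ as a left module over the skew field $\cE'_0$. Moreover, $\cE'$ is the tensor product of $\cE'_0$ with an exterior algebra on $d$ generators. If $e\in\cE_i$ and $\cE_{d-i}e=0$, then $\cE'_{d-i}e=\cE'_0\cE_{d-i}e=0$, and so $e=0$. Thus $\cE$ is a Frobenius algebra. A Koszul algebra of finite global dimension is Artin--Schelter Gorenstein if and only if its $\Ext$-algebra is Frobenius \cite[Proposition 5.10]{Sm}. As $A$ has polynomial growth, (4) follows.
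\end{proof}

\subsection{Quantum matrices and Hopf algebras}\hfill

We can now characterize the amenable solutions.

\begin{theorem}\label{thm:matrices}
Let $(V,R)$ be a non-degenerate solution with $\dim V=d$, and let $B=B(V,R)$. The following conditions are equivalent.
\begin{enumerate}
\item $B$ has subexponential growth.
\item $B$ is left Noetherian.
\item $B$ is right Noetherian.
\item $\dim B_n\leq\binom{n+d^2-1}{n}$ for all $n$.
\item $(V,R)$ is amenable.
\end{enumerate}
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:amenable}(1), condition (1) implies (5). If (5) holds, then $(\widetilde V,\widetilde R)$ is amenable by Lemma~\ref{lem:amenable}(2). Theorem~\ref{thm:noeth}, applied to this solution of dimension $d^2$, gives (2), (3) and (4). Clearly (4) implies (1). Finally, a locally finite $\mathbb N$-graded algebra that is left or right Noetherian has subexponential growth \cite{SZ}. So each of (2) and (3) implies (1).
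\end{proof}

\begin{corollary}\label{cor:hopf}
A finitely generated coquasitriangular Hopf algebra $H$ of subexponential growth is left and right Noetherian, and $\GK H$ is an integer.
\end{corollary}
\begin{proof}
Choose a finite-dimensional subcoalgebra $C$ that contains $1$ and generates $H$ as an algebra. Let $V$ be the comodule $C$ and let $R$ be its braiding. By Example~\ref{ex:cqt}, this solution is amenable. The matrix coefficients of $V$ span $C$. They satisfy the defining relations of $B(V,R)$, because $R$ is a comodule map. Hence the graded algebra $\bigoplus_nC^n$ is a homomorphic image of $B(V,R)$, and so is $H$. By Theorem~\ref{thm:matrices}, $H$ is Noetherian. By Theorem~\ref{thm:noeth}, applied to $(\widetilde V,\widetilde R)$, the function $n\mapsto\dim C^n$ is eventually polynomial. So $\GK H$ is an integer.
\end{proof}

In particular, all $2$-cocycle twists of the coordinate ring of an affine algebraic group are Noetherian, over any field.

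We finish with the limits of these results. Some growth assumption is necessary in Theorem~\ref{thm:noeth}, as the solutions of Gurevich \cite{Gu} show. We have imposed it on $B(V,R)$, and we do not know whether subexponential growth of $A(V,R)$ alone makes $A(V,R)$ Noetherian for every non-degenerate solution. Non-degeneracy cannot be dropped from that question. For the idempotent solution $r(x,y)=(y,y)$ on two points, the structure algebra has Gelfand--Kirillov dimension one and is left but not right Noetherian \cite[Section 5]{CJVV}. Our method does not cover such one-sided cases.

\end{document}
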